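\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\unk}{\mathord{?}}

\begin{document}

\title{On the Amount of Randomness in Fast Finitary Codings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study how many random bits it takes to generate a random field on $\Z^d$ exactly and locally. Let $X$ be any finite-valued finitary factor of an i.i.d.\ process whose coding radius has exponential tails.
\begin{itemize}
\item We show that $X$ is a finitary factor of a \emph{finite-valued} i.i.d.\ process, again with exponential tails. For the subcritical Ising model in dimension $d\ge2$, this settles a problem left open by Spinka, who obtained stretched-exponential tails.
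\item We then show that \emph{every} finite-valued i.i.d.\ process with more entropy than $X$ can serve as the source. In particular, one fair coin per site generates the subcritical Ising model with exponential tails.
\end{itemize}
A source with less entropy than $X$ cannot generate it at all, and for the Ising model no source gives tails that are lighter than exponential.
\end{abstract}

\section{Introduction}

Many random fields of statistical mechanics can be sampled exactly by a local algorithm. Each site of $\Z^d$ holds an independent random variable, inspects a growing ball around itself, and eventually commits to its output. Such an algorithm is called a \emph{finitary coding}, and the distance inspected is its \emph{coding radius}. There has long been a gap between codings that may use unlimited randomness at each site and codings that get a fixed number of bits. The best known example is the Ising model at inverse temperature $\beta<\beta_c$. With unlimited randomness, van den Berg and Steif~\cite{BS99} achieved a radius with exponential tails. With finitely many bits per site, Spinka~\cite{Spi20a} achieved stretched-exponential tails, and left open whether exponential tails are possible for $d\ge 2$. The general question is whether
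\begin{center}
$\mathsf{FAST}\ \stackrel{?}{=}\ \mathsf{FAST}_{\mathrm{fin}}$.
\end{center}
The class $\mathsf{FAST}$ consists of the finite-valued random fields that have a finitary coding with exponential tails from some i.i.d.\ source. For $\mathsf{FAST}_{\mathrm{fin}}$, the source must be finite-valued too.

A finitary coding is a Las Vegas algorithm in the $\mathsf{LOCAL}$ model, run on a grid without identifiers~\cite{HSW17,GR23}. Exponential tails imply that any $n$ sites finish in $O(\log n)$ rounds with high probability. We use ideas from distributed computing to answer two questions about such algorithms: (A) do finitely many bits per site suffice, and (B) if so, how many?

\subsection{An Overview of Earlier Work on Entropy vs.\ Radius}

\paragraph{Unlimited Randomness:} The coding of van den Berg and Steif uses coupling from the past~\cite{PW96}. Exponential tails were later obtained for all subcritical Potts and random-cluster models by Harel and Spinka~\cite{HS22}, and for Markov random fields with exponential strong spatial mixing by Spinka~\cite{Spi20b}.

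\paragraph{Finite Alphabets:} Van den Berg and Steif also coded the subcritical Ising model from a finite-valued source, by moving unused bits to the sites that need them. They asked whether the inspected volume can then have finite expectation. Spinka~\cite{Spi20a} showed that it can, with tails $\exp(-r^\gamma)$ for some $\gamma>0$. The same type of bound holds for the other models above~\cite{HS22,Spi20b}. To our knowledge, these are the best previous bounds for $d\ge2$.

\paragraph{Nearly Optimal Entropy:} On $\Z$, Keane and Smorodinsky~\cite{KS77} coded any finite-valued i.i.d.\ process from any one of larger entropy. Harvey, Holroyd, Peres and Romik~\cite{HHPR07} did so with exponential tails, and also treated Markov chains. Meyerovitch and Spinka~\cite{MS24} proved that every finite-valued finitary factor of an i.i.d.\ process on $\Z^d$ has a finitary coding from a finite-valued source of nearly the same entropy. Their theorem makes no assumption on the tails and does not preserve them. The papers \cite{Spi20a,MS24} are the closest to ours.

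\paragraph{Scarce Randomness in Distributed Algorithms:} Ghaffari and Kuhn~\cite{GK19} showed that polylogarithmic-time algorithms for locally checkable problems need only one random bit per polylogarithmic neighborhood. The nodes of a ruling set collect the bits around them and make the random choices for their whole clusters. They also lowered error probabilities through shattering: failures that are far apart are independent, so a ruling set of the failed nodes is very small. Their algorithms may lose polylogarithmic factors and may output any valid solution. We can lose only a constant factor, and must reproduce a given law exactly.

\subsection{Our Contribution}

We combine the two ideas of Ghaffari and Kuhn. A first phase determines almost all outputs and leaves a shattered set of sites. A second phase finishes these sites. It computes ruling sets at doubling scales, whose members collect randomness from a very sparse supply. The second phase is a general tool (Theorem~\ref{thm:finish}), which we use once for each of our questions.

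\subsubsection{Direction 1 --- Do finitely many bits per site suffice?}

They do: Theorem~\ref{thm:finite} shows that $\mathsf{FAST}=\mathsf{FAST}_{\mathrm{fin}}$ in every dimension. It assumes no Markov property, no monotonicity, and no regularity of the given coding beyond measurability.

There are two obstacles. First, a coding of radius $r$ may read far more than $r^d$ bits. Coupling from the past, for instance, may read about $r^{d+1}$, and no ball of radius $O(r)$ stores that many. We therefore never generate the source in the second phase. We only generate answers to questions about it, each from its conditional law, in the spirit of~\cite{MS24}. If each site asked at each scale whether it is finished, we would still lose a logarithmic factor. The ruling sets remove this factor, since one question serves a whole cluster.

Second, finitely many digits of a continuous source may predict an output well without ever determining it. We generate the source in such a way that wrong predictions occur only near explicitly marked sites. This step borrows the control of conditional probabilities used for the algorithmic local lemma~\cite{MR98,FG17}, and is related to domination by product measures~\cite{LSS97}.

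\subsubsection{Direction 2 --- Source entropy vs.\ coding radius}

One might expect that saving entropy makes the tails heavier. Theorem~\ref{thm:entropy} shows that it affects only the constants: every finite-valued i.i.d.\ source with more entropy than $X$ codes $X$ with exponential tails. Corollary~\ref{cor:models} lists the consequences for the models above. The remark after it explains why both the entropy threshold and the form of the tails are optimal.

\section{Model and Preliminaries}

\paragraph{Processes:} Fix $d\ge1$. Distances on $\Z^d$ are taken in the maximum norm, and $B(v,r)$ is the ball of radius $r$ around $v$. Paths and connected components refer to steps of length $1$. We order sites lexicographically; this order is invariant under translations. A \emph{process} is a translation-invariant random field on $\Z^d$ with values in a standard Borel space. We write $H$ for entropy in bits and $H_2$ for the binary entropy function. The entropy of a finite-valued process is
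\[
h(X)=\lim_{m\to\infty}m^{-d}H\big(X_{\{0,\dots,m-1\}^d}\big).
\]

\begin{definition}[Fast Coding]
Let $Y$ be a process and let $X=\varphi(Y)$ take values in a countable set $A$, where $\varphi$ is measurable and commutes with translations. A \emph{rule of radius $r$} is a Borel function $\varphi_r$ of $Y_{B(0,r)}$, with values in $A\cup\{\unk\}$, that almost surely equals $X_0$ or $\unk$. Given a rule for each $r$, the \emph{coding radius} $R_v$ is the least $r$ for which the rule, translated to $v$, does not return $\unk$. The coding is \emph{fast} if the rules can be chosen so that $\Pr[R_0>r]\le Ce^{-cr}$ for some $C,c>0$. We write $Y\leadsto X$ if some fast coding of $Y$ has the law of $X$.
\end{definition}

We may assume that $\varphi_r$ returns $\unk$ exactly when $R_0>r$. Fast codings compose: apply the first rule of radius $r$ at all sites of $B(0,r)$, then apply the second one, and take a union bound. Fast codings of independent sources can also be run side by side. We use the following theorem, which extends from $\Z$ to $\Z^d$ by applying it separately on each line parallel to the first axis.

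\begin{theorem}[\cite{HHPR07}]\label{thm:hhpr}
If $\xi$ and $\zeta$ are finite-valued i.i.d.\ processes on $\Z$ with $H(\xi_0)>H(\zeta_0)$, then $\xi\leadsto\zeta$.
\end{theorem}

\paragraph{Moving Randomness:} Let $\nu$ be a law on a finite set, some of whose symbols are called \emph{final}. A \emph{$\nu$-word} is a sequence of independent samples from $\nu$, stopped at the first final one. A \emph{$\nu$-supply of density $\sigma$} is an i.i.d.\ process in which a site holds a sample from $\nu$ with probability $\sigma$ and is empty otherwise. Its entropy is $H_2(\sigma)+\sigma H(\nu)$. The next lemma is a version of Meshalkin's parenthesis matching~\cite{Mes59}.

\begin{lemma}\label{lem:supply}
Let $P\subseteq\Z^d$ be a translation-invariant, finitely dependent random set. Let $D$ be an independent $\nu$-supply of density $\sigma$, where $\sigma\cdot\nu(\text{final})>\Pr[0\in P]$. There is a fast coding of $(P,D)$ that gives a word to each site of $P$, such that, given $P$, these are independent $\nu$-words.
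\end{lemma}
\begin{proof}
Scan a line parallel to the first axis, keeping a stack. At site $u$, first push $u$ if $u\in P$. Then, if $D_u$ is a symbol and the stack is nonempty, append the symbol to the word of the top site, and pop that site if the symbol is final. The word of $v\in P$ is defined by starting at $v$ with an empty stack. Starting earlier gives the same word.

If $v$ is still on the stack after $n$ sites, then these sites contain fewer final symbols than points of $P$. The difference of the two counts is a sum of bounded, finitely dependent variables with positive mean. Hoeffding's inequality, applied to each residue class modulo a large constant, shows that this has probability exponentially small in $n$.

Finally, fix $P$ and finitely many of its sites, and start each line at the first of them. Each symbol is a fresh sample from $\nu$, and its recipient is determined before its value is read. So the scan has the same law as one in which each recipient reads from its own i.i.d.\ sequence.
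\end{proof}

\paragraph{Tokens:} From now on $X$ has a finite alphabet, of size at most $q$, where $q\ge2$. A \emph{token} is a pair $(k,i)$ of independent variables, where $\Pr[k=n]=2^{-n}$ for $n\ge1$ and $i$ is uniform in $\{1,\dots,q\}$. In the \emph{token process of density $\theta$}, each site independently holds a token with probability $\theta$. One token pays for one exact sample, by a dyadic expansion in the style of Knuth and Yao~\cite{KY76}.

\begin{lemma}\label{lem:token}
Every law $\mu$ on at most $q$ points is the law of some function $f_\mu$ of a token. For $\theta\le1/3$, the token process of density $\theta$ has a fast coding from a finite-valued i.i.d.\ process whose entropy tends to $0$ with $\theta$.
\end{lemma}
\begin{proof}
We have $\sum_a\lfloor2q\mu(a)\rfloor\ge q$. Hence there is a law $\nu_1\le2\mu$ whose values are multiples of $1/q$. Repeating this with the law $2\mu-\nu_1$, and so on, gives $\mu=\sum_{n\ge1}2^{-n}\nu_n$. The function $f_\mu$ uses $i$ to sample from $\nu_k$.

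For the second claim, apply Lemma~\ref{lem:supply} with an i.i.d.\ set $P$ of density $\theta$ and with $\sigma=3\theta$. Let $\nu$ give mass $1/2$ to one non-final symbol and mass $1/(2q)$ to each of $q$ final symbols. The length and the last symbol of a $\nu$-word form a token.
\end{proof}

\section{Finishing a Shattered Process with Scarce Randomness}

This section describes the second phase. Its input is a finite amount of information about the source, which already determines almost all outputs.

\begin{definition}[Summary]
Let $X$ be a coding of an i.i.d.\ process $Y$, with coding radii $R_v$. Let $m$ be a positive integer and $\eta=m^{-12d}$. A finite-valued process $S$, jointly translation-invariant with $Y$, is an \emph{$m$-summary} if the following hold. All functions below commute with translations.
\begin{itemize}
\item[\textup{(S1)}] Each symbol $S_v$ specifies a \emph{cell} containing $v$. The cells partition $\Z^d$ and have diameter at most $m$. Given $S$, the restrictions $Y_Q$ to the cells $Q$ are independent, and the law of $Y_Q$ is a function of $S_Q$.
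\item[\textup{(S2)}] There is a set $\Bad$ of \emph{bad} sites such that whether $v\in\Bad$ is a function of $Y_{B(v,m)}$. Some function of $S_{B(v,m)}$ almost surely equals $\unk$ if $v\in\Bad$, and equals $X_v$ otherwise.
\item[\textup{(S3)}] $\Pr[0\in\Bad]\le\eta$, and $\Pr[R_0>r]\le\eta e^{-r/m}$ for all $r\ge m$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:finish}
Let $m$ be sufficiently large in terms of $d$. Let $S$ be an $m$-summary of a coding of $X$, and let $\Theta$ be a token process of density $\theta=m^{-1/2}$, independent of $(Y,S)$. Then $(S,\Theta)\leadsto X$.
\end{theorem}
\begin{proof}
We define a procedure that learns $X$ by asking questions about $Y$. Lemmas~\ref{lem:trouble} and~\ref{lem:paths} show that it works in sparse finite regions. Lemma~\ref{lem:law} shows that the answers can be generated from the tokens without changing the law of the output. Lemma~\ref{lem:local} shows that the resulting coding is fast.
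\end{proof}

\subsection{The Procedure}

The sites outside $\Bad$ obtain their outputs from (S2). The others are handled in stages $j=0,1,2,\dots$, where stage $j$ has scale $r_j=2^jm$. Let $P_j$ be the set of sites without an output before stage $j$, so $P_0=\Bad$. The \emph{zones} of stage $j$ are the connected components of
\[
Z_j=\bigcup_{i\le j}\ \bigcup_{v\in P_i}B(v,3r_i).
\]
An infinite zone does nothing. A finite zone first computes a ruling set. It scans its sites of $P_j$ in order, and makes a site a \emph{leader} if no earlier leader of this stage is within distance $r_j$. Each of its sites of $P_j$ joins the \emph{team} of the first leader within distance $r_j$. Any two leaders of stage $j$, even in different zones, are more than $r_j$ apart.

The zone then goes through its leaders in order. A leader $x$ with team $T$ does the following, always spending the first unspent token of $B(x,r_j)$.
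\begin{enumerate}
\item If $B(x,r_j)$ contains at most $|T|$ unspent tokens, it stops.
\item It spends one token and asks: is $R_v\le r_j$ for all $v\in T$? If not, it stops.
\item For each $v\in T$ in order, it spends one token and asks for $X_v$. The answer is the output of $v$.
\end{enumerate}
Given that it is asked, each question is answered by the values of $Y$ within distance $r_j$ of $T$. Every cell that meets this region lies within distance $2r_j$ of $T$, and hence inside the zone.

In the \emph{ideal run}, the questions are answered truthfully from $Y$. This run uses the positions of the tokens but not their values.

\subsection{The Zones Are Sparse}

Let $E(v,0)$ be the event $v\in\Bad$. For $j\ge0$ and $r=r_j$, let $E(v,j+1)$ be the event that at least one of the following holds:
\begin{itemize}
\item[(a)] some $u\in B(v,2r)$ has $R_u>r$;
\item[(b)] $B(v,4r)$ contains at least $\theta r^d/2$ bad sites;
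\item[(c)] for some $x\in B(v,r)$, the ball $B(x,r)$ initially contains at most $\theta r^d$ tokens.
\end{itemize}
The event $E(v,i)$ depends only on $Y$ and the token positions in $B(v,3r_i)$. Events whose balls are pairwise disjoint are therefore independent. Below, $C_d$ denotes constants that depend only on $d$.

\begin{lemma}\label{lem:trouble}
For all $v$ and $i$, we have $\Pr[E(v,i)]\le C_d\,m\eta\,r_i^d\,e^{-r_i/(2m^2)}$. In the ideal run, if $v\in P_{j+1}$ and the zone of $v$ at stage $j$ is finite, then $E(v,j+1)$ occurs.
\end{lemma}
\begin{proof}
For $i=0$ the bound follows from (S3). Let $i=j+1$ and $r=r_j=r_i/2$. Event (a) has probability at most $(5r)^d\eta e^{-r/m}$.

For (b), split $B(v,4r)$ into residue classes modulo $2m+1$. There are at most $(3m)^d$ classes, each of size at most $n=(4r/m)^d$, and the sites of one class are bad independently. If (b) holds, some class has at least $k=\lceil\theta r^d/(2(3m)^d)\rceil$ bad sites. For large $m$ we have $n/k\le2\cdot12^d\sqrt m\le m/e^2$ and $k\ge r/m^2$. So the probability of (b) is at most
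\[
(3m)^d(en\eta/k)^k\le(3m)^d(m\eta/e)^k\le(3r)^d\,m\eta\,e^{-r/m^2}.
\]
For (c), the expected number of tokens in $B(x,r)$ is at least $2\theta r^d$. A Chernoff bound gives probability at most $(3r)^de^{-\theta r^d/4}$. This is at most $(3r)^d\eta e^{-r/m^2}$ for large $m$, because $\theta r^d/4\ge\sqrt m/8+r/m^2$.

For the second claim, let $v\in P_j$ have leader $x$ and team $T$, and suppose that (a), (b) and (c) all fail. We count the tokens of $B(x,r)$ spent before the turn of $x$. They were spent by leaders in $B(x,2r)$. The leaders of stage $i$ are more than $r_i$ apart, so Step~2 accounts for at most
\[
\sum_{i\le j}(4r/r_i+1)^d\le2\cdot5^d(r/m)^d\le\theta r^d/2
\]
tokens. The tokens spent in Step~3 correspond to distinct bad sites of $B(x,3r)\setminus T$. As (b) fails, there are fewer than $\theta r^d/2-|T|$ of them. As (c) fails, more than $|T|$ tokens remain, and $x$ passes Step~1. As (a) fails, it passes Step~2. Thus $v\notin P_{j+1}$.
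\end{proof}

Call the ball $B(v,3r_i)$ \emph{active} if $E(v,i)$ occurs, and let $Z^*$ be the union of the active balls. We need more than the finiteness of its components: a long path must spend a constant fraction of the distance outside $Z^*$. Estimates of this kind are familiar from first-passage percolation on Boolean models; see~\cite{GT17}.

\begin{lemma}\label{lem:paths}
Let $\lambda=1/(84m^2)$ and $t\ge1$. With probability at least $1-e^{-\lambda t/2}$, every path from $0$ to a site at distance $t$ contains more than $t/4$ sites outside $Z^*$.
\end{lemma}
\begin{proof}
Suppose that some path violates this. We may assume that it is self-avoiding. Cover its sites in $Z^*$ by finitely many active balls. Selecting greedily by decreasing radius, we obtain pairwise disjoint active balls that still cover these sites after their radii are tripled.

Now walk along the path. If the current site lies in none of the tripled balls, count it and move on. Otherwise, pick a tripled ball containing it, jump to the last site of the path in that ball, and move on. This picks $k\ge1$ distinct balls, with centers $v_1,\dots,v_k$ and original radii $\rho_1,\dots,\rho_k$. Let $g_{l-1}$ be the number of sites counted just before the $l$-th ball, and $g_k$ the number counted after the last one. Counted sites are outside $Z^*$, so $\sum_lg_l\le t/4$. Also $t\le\sum_lg_l+\sum_l(6\rho_l+1)$. Together these give
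\begin{equation}\label{eq:gain}
\sum_{l=1}^k(7\rho_l-g_{l-1})\ge t/2 .
\end{equation}
Put $v_0=0$ and $\rho_0=1$. The center $v_l$ is within distance $3\rho_{l-1}+g_{l-1}+1+3\rho_l$ of $v_{l-1}$. Given the radii, the gaps and $v_{l-1}$, it therefore has at most $(15\rho_{l-1}\rho_l(g_{l-1}+1))^d$ possible positions. The balls are disjoint, so they are active independently. We take a union bound over all such sequences, and multiply each term by $\exp(\lambda\sum_l(7\rho_l-g_{l-1})-\lambda t/2)$, which is at least $1$ by~\eqref{eq:gain}. This bounds the probability by $e^{-\lambda t/2}\sum_{k\ge1}w^k$, where
\[
w=15^d\sum_{g\ge0}(g+1)^de^{-\lambda g}\ \sum_{i\ge0}(3r_i)^{2d}e^{21\lambda r_i}\Pr[E(0,i)].
\]
The first sum is at most $C_dm^{2d+2}$. By Lemma~\ref{lem:trouble}, the second is at most
\[
C_d\,m\eta\sum_ir_i^{3d}e^{-r_i/(4m^2)}\le C_d\,m^{6d+1}\eta .
\]
Hence $w\le C_dm^{8d+3}\eta\le1/2$ for large $m$.
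\end{proof}

In particular, all components of $Z^*$ are almost surely finite. Induction on $j$, using Lemma~\ref{lem:trouble}, now shows that almost surely, in the ideal run,
\begin{equation}\label{eq:ideal}
v\in P_j\text{ implies }E(v,j),\qquad Z_j\subseteq Z^*,\qquad\text{and all zones are finite.}
\end{equation}
Since $\Pr[E(v,j)]\to0$ as $j\to\infty$, every site $v$ eventually outputs $X_v$.

\subsection{Running the Procedure Without the Source}

The \emph{block} of a zone is the union of the cells contained in it. When the zone asks a question, define a law $\mu$ for the answer as follows. Take the product of the laws in (S1) over the cells of the block. Condition it on all answers given so far to leaders in the zone, in this stage or earlier ones. Let $\mu$ be the resulting law of the new answer.

In the \emph{simulated run}, the answer is $f_\mu$ applied to the token spent on the question. This run is a function of $(S,\Theta)$ alone, and it commutes with translations. To define it on every input, let a zone do nothing if its data are inconsistent or have probability zero.

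\begin{lemma}\label{lem:law}
The joint law of $S$, the token positions, and all questions and answers is the same in the two runs. In particular, the output of the simulated run has the law of $X$.
\end{lemma}
\begin{proof}
Let $\mathcal G_j$ consist of $S$, the token positions, and the questions and answers before stage $j$. It determines the zones of stage $j$. We show by induction that $\mathcal G_j$ has the same law in both runs, and that the following hold given $\mathcal G_j$.
\begin{itemize}
\item[(i)] In the ideal run, the restrictions of $Y$ to the blocks of stage $j$ and to the remaining cells are independent. Each block has the law from (S1), conditioned on the earlier answers in its zone. Each remaining cell has the law from (S1).
\item[(ii)] In the simulated run, the unspent tokens are independent and have their original law.
\end{itemize}
This is clear for $j=0$. Assume it for $j$. Inside a zone, the next question and the next token are determined by $\mathcal G_j$ and the zone's previous answers.

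In the ideal run, the finite list of answers of a zone is a function of $Y$ on its block. By (i), the lists of different zones are independent given $\mathcal G_j$, and each successive answer has the conditional law $\mu$ defined above. By (ii) and Lemma~\ref{lem:token}, the same is true in the simulated run. So $\mathcal G_{j+1}$ has the same law in both runs.

Conditioning independent blocks on one function of each keeps them independent. Each block of stage $j$ lies in a block of stage $j+1$, so (i) persists. In the simulated run, a given list of answers identifies the tokens that were spent, and whether it occurs depends only on those tokens. So (ii) persists as well.
\end{proof}

\begin{lemma}\label{lem:local}
The simulated run is a fast coding of $(S,\Theta)$.
\end{lemma}
\begin{proof}
Let $t\ge64m$, and let $J$ be the largest index with $r_J\le t/64$. Put $Z_\infty=\bigcup_jZ_j$. Call an input \emph{typical} if $0\notin P_{J+1}$ and every path from $0$ to distance $t$ has more than $t/4$ sites outside $Z_\infty$. By Lemma~\ref{lem:law}, Lemma~\ref{lem:paths} and~\eqref{eq:ideal}, the input is atypical with probability at most $e^{-\lambda t/2}+\Pr[E(0,J+1)]$. Since $t/64<r_{J+1}\le t$, this is exponentially small in $t$. It remains to show that every input $\omega'$ that agrees with a typical input $\omega$ on $B(0,t+m)$ gives the same output at $0$.

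In the run on $\omega$, let $\kappa(x)$ be the least number of sites outside $Z_\infty$ on a path from $0$ to $x$. This function changes by at most $1$ in one step, and it is constant on every zone. Set
\[
\Lambda_j=\{x:\kappa(x)\le t/4-4r_j\}.
\]
Then $\Lambda_0\subseteq B(0,t)$ and $0\in\Lambda_{J+1}$. Moreover, $\Lambda_j$ contains every site within distance $4r_j$ of $\Lambda_{j+1}$.

The \emph{state} of a site before stage $j$ records its input, whether its token is spent, its membership in $P_0,\dots,P_j$, its output if it has one, and its teams, questions and answers as a leader. We claim that the two runs have the same states on $\Lambda_j$ before stage $j$. For $j=0$ this follows from (S2).

Assume the claim for $j$. Whether a site lies in $Z_j$ depends only on the states within distance $3r_j$. So $Z_j$ is the same in both runs at all sites within distance $1$ of $\Lambda_{j+1}$. Let $x\in\Lambda_{j+1}$. If $x\notin Z_j$, nothing happens at $x$ in either run. Otherwise, the zone of $x$ in the run on $\omega$ lies inside $\Lambda_{j+1}$. It is therefore also a zone in the run on $\omega'$, with the same states. The actions of a zone depend only on the states inside it, so $x$ has the same new state in both runs.

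This proves the claim. For $j=J+1$ it says that the outputs at $0$ agree.
\end{proof}

\section{Source Entropy vs.\ Coding Radius}

We now construct two summaries. The first has a finite but uncontrolled amount of entropy. The second starts from a finite-valued source and has almost no more entropy than $X$.

\subsection{Finitely Many Bits Per Site}

\begin{theorem}\label{thm:finite}
Let $X$ be a finite-valued process on $\Z^d$ with $U\leadsto X$ for some i.i.d.\ process $U$. Then $\zeta\leadsto X$ for some finite-valued i.i.d.\ process $\zeta$.
\end{theorem}
\begin{proof}
We construct a new coding of $X$ that has an i.i.d.\ $m$-summary, with $m$ as large as we like. Theorem~\ref{thm:finish} and Lemma~\ref{lem:token} then give the result.

We may assume that $U_v$ is uniform in $[0,1]$. Let $\varphi_r$ be the given rules, which return $\unk$ with probability at most $C_0e^{-c_0r}$. For a large integer $L$, put
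\[
m=L^{d+2},\qquad N=(4L+1)^d,\qquad\delta=2^{-L}.
\]
Let $F_v$ be the value of $\varphi_L$ at $v$. Split $U_v$ into its first $b$ binary digits $\hat U_v$ and the remaining digits, which form an independent uniform variable $V_v\in[0,1]$. By martingale convergence, for large enough $b$ there is a prediction $G_v$, given by a fixed function of $\hat U_{B(v,L)}$, such that the event $\mathcal E_v=\{G_v\ne F_v\}$ satisfies
\begin{equation}\label{eq:predict}
\Pr[\mathcal E_v]\le\delta(\delta/N)^N .
\end{equation}

\paragraph{Construction:} The new source is $Y_v=(\hat U_v,\pi_v,M_v,W_v)$, with independent components. The \emph{priority} $\pi_v$ is uniform in $\{1,\dots,2^L\}$. The \emph{mark} $M_v$ is $1$ with probability $\delta$ and $0$ otherwise. The variable $W_v$ is uniform in $[0,1]$.

We assign the variables $V_u$ in $2^L$ rounds, with site $u$ acting in round $\pi_u$. At the start of a round, let $p_v$ be the probability of $\mathcal E_v$ when $\hat U$ and the assigned variables are fixed and the unassigned ones are uniform. For an acting site $u$, let $p_v(s)$ be the same probability with $V_u=s$ fixed in addition. Its average over $s$ is $p_v$. By Markov's inequality, the set
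\[
\{s\in[0,1]:\ p_v(s)>(N/\delta)p_v\text{ for some }v\in B(u,L)\}
\]
has measure at most $\delta$. Add to it the shortest interval $[0,a]$ that makes its measure exactly $\delta$, and call the result $I_u$. Using $W_u$ and the inverse distribution function, draw $V_u$ uniformly from $I_u$ if $M_u=1$, and uniformly from $[0,1]\setminus I_u$ otherwise.

Given $\hat U$, $\pi$ and the earlier rounds, the variables assigned in one round are independent and uniform in $[0,1]$. Hence $U=(\hat U,V)$ has the correct law. Applying the original coding to $U$ gives a coding of $X$ from $Y$.

\paragraph{Summary:} Let $S_v=(\hat U_v,\pi_v,M_v)$, with single sites as cells. Then (S1) holds. Call $v$ \emph{good} if the sites of $B(v,L)$ have distinct priorities and no marks, $G_v\ne\unk$, and $\Pr[\mathcal E_v\mid\hat U]<(\delta/N)^N$. All other sites are bad. Goodness is a function of $S_{B(v,L)}$.

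If $v$ is good, then at most one site of $B(v,L)$ acts in each round, and it raises $p_v$ by a factor of at most $N/\delta$. This happens at most $N$ times, so the final value of $p_v$ is less than $1$. That value is the indicator of $\mathcal E_v$. Hence $F_v=G_v\neq\unk$, and so $X_v=G_v$ almost surely. This proves (S2). By~\eqref{eq:predict} and Markov's inequality, for large $L$,
\[
\Pr[0\in\Bad]\le N^2\delta+N\delta+(C_0e^{-c_0L}+\delta)+\delta\le m^{-12d}.
\]

\paragraph{Coding Radius:} The value $V_u$ depends on $Y_{B(u,2L)}$ and on those $V_w$ with $w\in B(u,2L)$ and $\pi_w<\pi_u$. A \emph{chain} is a sequence of sites with strictly decreasing priorities and with steps of length at most $2L$. If no chain of $k\ge1$ steps starts at $u$, then $Y_{B(u,2Lk)}$ reveals this fact and determines $V_u$. Such a chain exists with probability at most $N^k/k!\le e^{eN-k}$.

For $r\ge m$, our rule of radius $r$ tries to compute $U$ on $B(0,\lfloor r/2\rfloor)$ in this way, with $k=\lfloor r/(4L)\rfloor$, and then applies $\varphi_{\lfloor r/2\rfloor}$. It returns $\unk$ with probability at most
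\[
(r+1)^de^{eN+1-r/(4L)}+C_0e^{-c_0\lfloor r/2\rfloor}\le e^{-r/(8L)}\le m^{-12d}e^{-r/m}.
\]
These inequalities hold for all $r\ge m$ once $L$ is large, because $r/L\ge\max\{L^{d+1},\sqrt r\}$ while $N=O(L^d)$. This proves (S3).
\end{proof}

\subsection{Any Source with More Entropy}

\begin{theorem}\label{thm:entropy}
Let $X$ be a finite-valued process on $\Z^d$ with $U\leadsto X$ for some i.i.d.\ process $U$. Then $\xi\leadsto X$ for every finite-valued i.i.d.\ process $\xi$ with $H(\xi_0)>h(X)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:hhpr}, it suffices to find finite-valued i.i.d.\ processes $\zeta\leadsto X$ with entropy arbitrarily close to $h(X)$. By Theorem~\ref{thm:finite}, we may start from a fast coding of $X$ from an i.i.d.\ process $Y$ with a finite alphabet $\Sigma$. Let $R_v$ be its coding radii.

Fix $0<\varepsilon<1/2$, let $L$ be large, and put $m=L^2$. Let $\Bad=\{v:R_v>L\}$. Put $F_v=\unk$ for $v\in\Bad$ and $F_v=X_v$ otherwise. The exponential tails give (S3) for large $L$.

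\paragraph{Packing Cubes:} Let $Q_0=\{0,\dots,m-1\}^d$, and let $\ell$ be much larger than $m$. Make each site a \emph{seed} with probability $\ell^{1/2-d}$, independently of the other sites and of $Y$. Let $s(v)$ be the first seed in $B(v,\ell)$, if there is one. Select the cube $c+Q_0$ if all its sites have the same seed $s(v)=s$ and $c-s\in m\Z^d$. Two selected cubes that meet have the same seed, and hence coincide.

A site $v$ lies in a selected cube whenever $B(v,\ell-m)$ contains a seed and $B(v,\ell+m)\setminus B(v,\ell-m)$ contains none. The expected numbers of seeds in these two sets are of order $\sqrt\ell$ and $m/\sqrt\ell$. So we can choose $\ell$ such that a site is uncovered with probability less than $\varepsilon$, and the seeds have entropy at most $\varepsilon$.

\paragraph{Summary:} The \emph{interior} of a cube $Q$ is $\{v:B(v,L)\subseteq Q\}$. Its \emph{rim} is $\{v\in Q:B(v,2L)\not\subseteq Q\}$. Its \emph{record} lists $F$ on the interior and $Y$ on the rim, and is a function of $Y_Q$. The process $F$ is determined by $X$ and $\Bad$, and the rim has at most $4dLm^{d-1}$ sites. So for large $L$ the entropy of a record is at most
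\[
H(X_{Q_0})+m^dH_2(\Pr[0\in\Bad])+4dLm^{d-1}\log_2|\Sigma|\le(h(X)+\varepsilon)m^d .
\]
For a covered site $v$, let $S_v$ consist of the position of $v$ in its cube and the record of that cube. For an uncovered site, let $S_v=Y_v$. The cells are the selected cubes and the uncovered sites. Since the seeds are independent of $Y$, (S1) holds.

For (S2), it suffices to read $F_v$ from $S_{B(v,L)}$. If $v$ is in the interior of a selected cube, then $F_v$ is part of the record. Otherwise, every site of $B(v,L)$ is uncovered or lies in a rim. Then $S_{B(v,L)}$ reveals $Y_{B(v,L)}$, which determines $F_v$. Thus $S$ is an $m$-summary.

\paragraph{Randomness:} Given the seeds, $S$ consists of i.i.d.\ records at the corners of the selected cubes and, independently, i.i.d.\ copies of $Y_0$ at the uncovered sites. Both sets of sites are finitely dependent. The first has density at most $m^{-d}$, and the second has density less than $\varepsilon$. Apply Lemma~\ref{lem:supply} to each of them, with all symbols final. We use a supply of records of density $(1+\varepsilon)m^{-d}$ and an independent supply of copies of $Y_0$ of density $\varepsilon$. This gives a fast coding of $S$.

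By Lemma~\ref{lem:token}, for large $L$ the token process of density $m^{-1/2}$ needs a source of entropy at most $\varepsilon$. Let $\zeta$ consist of the seeds, the two supplies, and this source. Theorem~\ref{thm:finish} gives $\zeta\leadsto X$. For large $L$ we also have $H_2((1+\varepsilon)m^{-d})\le\varepsilon$, and therefore
\[
H(\zeta_0)\le(1+\varepsilon)(h(X)+\varepsilon)+H_2(\varepsilon)+\varepsilon\log_2|\Sigma|+3\varepsilon .
\]
The alphabet $\Sigma$ was fixed before $\varepsilon$, so this bound tends to $h(X)$ as $\varepsilon\to0$.
\end{proof}

\begin{corollary}\label{cor:models}
Let $d\ge2$. Each of the following processes on $\Z^d$ is a finitary factor, with exponential tails, of every finite-valued i.i.d.\ process of larger entropy:
\begin{itemize}
\item the Ising model at any $0<\beta<\beta_c$, for which one fair coin per site is such a source;
\item the ferromagnetic Potts model, with any number of states, at any $\beta<\beta_c$;
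\item the random-cluster model, with any cluster weight at least $1$, at any $p<p_c$.
\end{itemize}
\end{corollary}
\begin{proof}
Each of them has a fast coding from some i.i.d.\ process, by~\cite{BS99} for the Ising model and by~\cite{HS22} for the others. (An edge variable is stored at the first endpoint of the edge.) So Theorem~\ref{thm:entropy} applies. The Ising model has entropy less than one bit, because neighboring spins are correlated.
\end{proof}

\paragraph{Remark:} Neither bound in Theorem~\ref{thm:entropy} can be lowered. Factors do not increase entropy, so no source with $H(\xi_0)<h(X)$ works. For the tails, consider any finitary coding of the Ising model with $0<\beta<\beta_c$, and let $v=(2r+1,0,\dots,0)$. The variables $X_0\mathbf 1[R_0\le r]$ and $X_v\mathbf 1[R_v\le r]$ are independent, and the spins have mean zero. Hence $\mathbb E[X_0X_v]\le3\Pr[R_0>r]$. Griffiths' inequality gives $\mathbb E[X_0X_v]\ge(\tanh\beta)^{2r+1}$. So the tails cannot be lighter than exponential, even with unlimited randomness.

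\end{document}
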